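\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage[T1]{fontenc}
\usepackage[textwidth=14.5cm,textheight=22cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
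\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tI}{\widetilde{\mathcal{I}}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Orb}{\mathrm{Orb}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Comm}{\mathrm{Comm}}
\newcommand{\cdga}{\mathrm{cdga}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Eone}{\mathrm{E}^1_\infty}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\colim}{colim}

\title[Rational commutative ring $G$-spectra with norms]{An algebraic model for rational commutative ring $G$-spectra with norms, for all compact Lie groups, and equivariant elliptic cohomology}
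\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any compact Lie group and let $\cO$ be any $N_\infty$-operad or the commutative operad. We give an algebraic model for rational $\cO$-algebras in $G$-spectra. It consists of diagrams of commutative differential graded algebras over the cohomology rings of Weyl groups. Models with norms were previously known for finite groups, and Barnes, Greenlees and K\k{e}dziorek treated the circle group without norms. As an application we answer their question on elliptic cohomology: the circle-equivariant theory associated to an elliptic curve is represented by a strictly commutative orthogonal ring spectrum.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Rational equivariant commutative rings}
There are several notions of commutative ring in $G$-spectra. The weakest is that of a \emph{na\"ive-commutative} ring, an algebra over a non-equivariant $E_\infty$-operad with trivial action, denoted $\Eone$. The strongest is that of a commutative monoid in orthogonal $G$-spectra, which has a multiplicative norm for every finite index inclusion of subgroups. The $N_\infty$-operads of Blumberg and Hill \cite{BH} interpolate between the two. Rationally, one would like to describe all of them in algebra.

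For finite groups this has been done. The na\"ive case is in \cite{BGKfin}. Wimmer \cite{Wim} identified rational strictly commutative rings with diagrams of commutative differential graded algebras (cdgas) on the orbit category. Balderrama, Davies and Linskens \cite{BDL} and Tigilauri \cite{Tig} have recently treated incomplete systems of norms, and \cite{BDL} also covers global ultracommutative rings for finite groups.

For the circle group $\T$, Barnes, Greenlees and K\k{e}dziorek \cite[Theorem A]{BGK} showed that rational na\"ive-commutative rings are modelled by commutative algebras in the algebraic model $d\cA(\T)$ of \cite{BGKS}. They left the corresponding problem with norms open. Norms for compact Lie groups have since been studied in \cite{BM,HJS}, but we know of no algebraic model which includes them for a group of positive dimension.

Two difficulties arise in positive dimension. Rational $G$-spectra no longer split over the subgroups of $G$, so the norms must be made compatible with gluing data. Also, for general $G$ there is no algebraic model of rational $G$-spectra from which to start.

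\subsection*{Contents of Part 1 of this paper}
The following is proved as Theorem \ref{thm:main}.

\begin{thmA}
Let $G$ be a compact Lie group and let $\cO$ be an $N_\infty$-operad or the operad $\Comm$. There is an equivalence of $\infty$-categories
\[
\{\text{$\cO$-algebras in orthogonal $G$-spectra}\}[\text{rational equivalences}^{-1}]
\ \simeq\
d\cM(G,\cO)[\text{quasi-isomorphisms}^{-1}],
\]
where $d\cM(G,\cO)$ is the category of diagrams of rational cdgas of Definition \ref{def:model}.
\end{thmA}

The diagrams are indexed by an ordinary category, built from flags of subgroups and the component groups of their Weyl groups. They are algebras over a diagram of polynomial rings with zero differential, and they are subject to four homological conditions. The operad enters only through the finite index inclusions that are allowed in a flag.

For strictly commutative $\T$-spectra the model condenses to the following data (Theorem \ref{thm:circle}): derived $c$-complete $\Q[c]$-cdgas $N_1,N_2,\dots$, compatible maps $N_n\to N_m$ for $n\mid m$, a cdga $V$, and a map $V\to\cE^{-1}\prod_nN_n$. Omitting the maps $N_n\to N_m$ gives a complete variant of the model of \cite{BGK}. For finite $G$ our argument recovers the models recalled above.

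Stabilising Theorem A describes rational $G$-spectra, for every $G$, as certain differential graded modules over a diagram of graded rings (Corollary \ref{cor:modules}). We do not prove Greenlees' conjecture that rational $G$-spectra are modelled by an abelian category of injective dimension equal to the rank of $G$, and we make no use of it. Our comparisons are equivalences of $\infty$-categories, and we do not exhibit zig-zags of Quillen equivalences.

\subsection*{Summary of the chain of equivalences}
The proof passes through the functors below. Each is fully faithful on the image of those above it, and we identify the image at each stage. The notation is introduced in the sections shown.
\[
\xymatrix@R=1.5pc@C=3pc{
\Alg_{\cO,\Q}\ar[d]_{\text{fracture by dimension}} & \text{in $G$-spectra (Section \ref{sec:recoll})}\\
\Fun(\cP,\Alg_{\cO,\Q})\ar[d]_{\Gamma} & \text{in $G$-spectra (Section \ref{sec:prelim})}\\
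\Fun(\cP\times\cI,\CAlg_\Q)\ar[d]_{\text{subdivision}} & \text{in spectra (Sections \ref{sec:gamma} and \ref{sec:nonequiv})}\\
\Fun(\cP\times\Fl,\CAlg_\Q)\ar[d]_{\text{Koszul duality and formality}} & \text{in spectra (Section \ref{sec:alg})}\\
\Fun(\cP\times\cJ,\cdga)_{\cH/} & \text{in chain complexes (Section \ref{sec:alg})}
}
\]
The main new ingredient is $\Gamma$. Localise the $K$-fixed points at the subgroups which meet every component of $K$. Then both the norms and the restrictions to such subgroups become ring maps, and together they form a functor on a category $\cI$ of spans. This one functor carries all the compatibilities between norms and gluing.

Several ideas are borrowed. The fracture cube follows \cite{ACB,GS,BG}. The comparison of free algebras on a single stratum is Wimmer's strategy, and our point-set formula for $\Gamma$ combines his model of geometric fixed points with Kro's fibrant replacement \cite{Kro}. An analogous span category, of finite groupoids, appears in \cite{BDL}. Presenting spans by grids goes back to Liu and Zheng \cite{LZ}. The formality argument uses Chern--Weil theory in the form of \cite{FH}, together with a grading criterion in the tradition of Sullivan and Kaledin \cite{Sul,Lun}.

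\subsection*{Contents of Part 2 of this paper: elliptic cohomology}
Greenlees \cite{Gre} associated a rational $\T$-spectrum $EC$ to an elliptic curve $C$ with coordinate data. It is shown in \cite{BGK} that $EC$ is na\"ive-commutative, and the question is raised there whether it has a model as a commutative orthogonal $\T$-spectrum. It does, as we prove in Theorem \ref{thm:elliptic}.

\begin{thmB}
For every elliptic curve $C$ over a non-zero $\Q$-algebra and all coordinate data, the na\"ive-commutative ring $EC$ refines to a commutative orthogonal ring $\T$-spectrum. Its geometric norms can be taken to be induced by the multiplication isogenies of $C$. The space of refinements has uncountably many components.
\end{thmB}

\subsection*{Notation}
Throughout, $G$ is a compact Lie group of dimension $r$, and subgroups are closed. We write $K^\circ$ for the identity component of $K$, and $W_KL=N_KL/L$. The $\infty$-categories of genuine $G$-spectra and of $E_\infty$-rings are $\Sp^G$ and $\CAlg$, and a subscript $\Q$ denotes the rational objects. Cochains and cohomology have rational coefficients unless we say otherwise, and cdgas are rational and unbounded.

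\part{The equivalence with the algebraic model}

\section{Recollections}\label{sec:recoll}

\subsection{Operads and their algebras}
For an operad $\cO$ in $G$-spaces and a set $T$ with $n$ elements, put $\cO(T)=\mathrm{Bij}(\{1,\dots,n\},T)\times_{\Sigma_n}\cO(n)$. If $T$ is a $K$-set for some $K\le G$, this is a $K$-space.

We say $\cO$ is an \emph{$N_\infty$-operad} if each $\cO(n)$ is $\Sigma_n$-free and of $(G\times\Sigma_n)$-CW homotopy type, and each $\cO(T)^K$ is empty or contractible, being contractible when $K$ acts trivially on $T$. From now on $\cO$ is an $N_\infty$-operad or $\Comm$.

A finite $K$-set $T$ is \emph{admissible} if $\cO(T)^K\ne\emptyset$, and a subgroup $H\le K$ of finite index is admissible if $K/H$ is. Operadic composition shows that admissible sets are closed under restriction, subsets, disjoint unions and induction from admissible subgroups \cite{BH}.

Let $\Alg_\cO$ be the $\infty$-category obtained from $\cO$-algebras in orthogonal $G$-spectra by inverting the stable equivalences. We use the following standard facts.

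\begin{proposition}\label{prop:monadic}
The $\infty$-category $\Alg_\cO$ is presentable. The forgetful functor to $\Sp^G$ is conservative and preserves limits, filtered colimits and geometric realisations. Its left adjoint is given on positive cofibrant spectra by $\bP X=\bigvee_n\cO(n)_+\wedge_{\Sigma_n}X^{\wedge n}$.
\end{proposition}

Indeed, the positive stable model structure lifts to $\cO$-algebras. For $N_\infty$-operads see \cite[Proposition A.1]{BH} and \cite[Section 2.1]{BGK}. For $\Comm$ see \cite[Section III.8]{MM}, with the correction in \cite[Appendix B]{HHR}, and \cite{BM}. Cofibrations of algebras are $h$-cofibrations of spectra, and transfinite composites and geometric realisations are formed on underlying spectra, as in \cite[Chapter VII]{EKMM}. This gives the statement about colimits. Presentability follows by the Barr--Beck--Lurie theorem.

\subsection{Geometric fixed points}
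The functors $\Phi^K\colon\Sp^G\to\Fun(BW_GK,\Sp)$ are symmetric monoidal, preserve colimits, take $\Sigma^\infty A$ to $\Sigma^\infty A^K$, and jointly detect equivalences. Their homotopy groups are
\[
\Phi^K_jX=\colim_V\,[S^{j+V^K},X(V)^K]\cong\colim_{V^K=0}\pi^K_j(S^V\wedge X),
\]
where $V$ runs over representations of $K$.

Let $R$ be an $\cO$-algebra and $T=\coprod_iK/H_i$ an admissible $K$-set. For $H_i$-representations $V_i$, a point of $\cO(T)^K$ gives a map
\[
\bigwedge_iR(V_i)^{H_i}\cong\Big(\bigwedge_i\bigwedge_{K/H_i}R(V_i)\Big)^K\lra R\Big(\bigoplus_i\Ind_{H_i}^KV_i\Big)^K .
\]
Since $(\Ind_{H_i}^KV_i)^K\cong V_i^{H_i}$, smashing representatives together and applying this map defines a multilinear operation
\[
\mu_T\colon\bigotimes_i\Phi^{H_i}_*R\lra\Phi^K_*R .
\]
As $\cO(T)^K$ is connected, $\mu_T$ is independent of the point and invariant under $\Aut(T)$. For $T=K/H$ it is the \emph{geometric norm}.

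Call $L\le K$ \emph{full} if it meets every component of $K$. Let $\epsilon_K$ be the idempotent of the rational Burnside ring of $K$, inflated from $\pi_0K$, whose mark is $1$ on the full subgroups and $0$ on the others. If $\bar\rho$ is the reduced regular representation of $\pi_0K$, then $S^{\infty\bar\rho}\wedge X\simeq\epsilon_KX$ for rational $K$-spectra $X$.

\subsection{Spans of orbits}
Let $\Orb$ be the topological category of $G$-orbits, regarded as an $\infty$-category. For an orbit $S$, write $d(S)$ for the dimension of its isotropy groups. We need the following consequence of the Montgomery--Zippin theorem \cite[II.5.7]{Bre}.
\begin{equation}\label{eq:MZ}
\text{$\Map(G/H,G/K)=(G/K)^H$ is a finite disjoint union of $W_GH$-orbits.}
\end{equation}
These orbits correspond to the $K$-conjugacy classes of subgroups $L\le K$ which are conjugate in $G$ to $H$, and their stabilisers are the groups $W_KL$. Thus the $\infty$-groupoid of orbits over $G/K$ is $\coprod_{(L)}BW_KL$.

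A map of orbits isomorphic to $G/L\to G/K$ is \emph{full}, or \emph{admissible}, if $L\le K$ is. If $L\le K$ is full and $H\le K$ is admissible, then $L$ acts transitively on $K/H$. So the pullback of $G/L\to G/K\leftarrow G/H$ is the single orbit $G/(L\cap H)$. It is admissible over $G/L$ and full over $G/H$. It is also a homotopy pullback, since admissible maps are coverings.

We may therefore form the $\infty$-category $\cI$ whose objects are the orbits and whose morphisms are the spans
\[
S\xleftarrow{\ p\ }T\xrightarrow{\ q\ }S',\qquad\text{$p$ full, $q$ admissible.}
\]
The \emph{backward} maps ($q$ invertible) and the \emph{forward} maps ($p$ invertible) form an orthogonal factorisation system on $\cI$; see \cite[Sections 2 and 4]{HHLN}. Let $\cI_d$ be the full subcategory of orbits with $d(S)=d$. A full subgroup of $K$ of the same dimension equals $K$, so every morphism of $\cI_d$ is a forward map.

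\section{Preliminaries}\label{sec:prelim}

We now cut $\Alg_\cO$ into strata according to the dimension of the isotropy groups. This is possible because norms preserve dimension.

\subsection{Free algebras}
For $\Comm$, closely related calculations appear in \cite{Wim,BM}.

\begin{proposition}\label{prop:free}
For every $G$-spectrum $X$ and every $K\le G$, the operations $\mu_T$ induce a rational isomorphism
\[
\bigoplus_{T=\coprod K/H_i}\Big(\bigotimes_i\Phi_*^{H_i}X\Big)_{\Aut(T)}\lra\Phi^K_*\bP X,
\]
where $T$ runs over the isomorphism classes of admissible $K$-sets.
\end{proposition}

\begin{proof}
Both sides commute with sequential homotopy colimits. Every $G$-spectrum is such a colimit of spectra $F_VA$, with $V^G\neq0$ and $A$ a based $G$-CW complex, so we may take $X=F_VA$. Then $X(U)=\bO(V,U)\wedge A$, where $\bO(V,U)$ is the Thom space of the complement bundle over the space $\mathbf L(V,U)$ of isometric embeddings, and
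\[
(\bP X)(U)=\bigvee_n\big(\cO(n)_+\wedge\bO(V^n,U)\wedge A^{\wedge n}\big)/\Sigma_n .
\]
As $V\ne0$, the action of $\Sigma_n$ is free away from the base point. A $K$-fixed point of the quotient therefore determines a conjugacy class of homomorphisms $K\to\Sigma_n$. For a $K$-representation $U$ this gives
\[
(\bP X)(U)^K=\bigvee_{T}\big(\cO(T)^K_+\wedge\bO(V^T,U)^K\wedge(A^{\wedge T})^K\big)/\Aut(T),
\]
with each finite group $\Aut(T)$ acting freely away from the base point. Only admissible $T$ contribute, and for these $\cO(T)^K$ is contractible.

For any $K$-representation $V'$ we have
\[
\bO(V',U)^K\cong\bO(V'^K,U^K)\wedge\mathbf L(V'-V'^K,U-U^K)^K_+,
\]
and the last embedding space becomes contractible in the colimit over $U$. Rationally, $\Phi^K_*$ is the colimit of the shifted homology groups of the fixed point spaces. Hence the summand indexed by $T$ contributes the $\Aut(T)$-coinvariants of the rational homotopy of
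\[
F_{(V^T)^K}(A^{\wedge T})^K\cong\bigwedge_iF_{V^{H_i}}A^{H_i}.
\]
The same formula for $\bO(V,U)^{H_i}$ identifies $\Phi^{H_i}_*X$ with $\pi_*F_{V^{H_i}}A^{H_i}$. Under these identifications $\mu_T$ is induced by direct sum of embeddings. It is thus the K\"unneth isomorphism followed by passage to coinvariants.
\end{proof}

\subsection{Lifting localisations}
For $D\subseteq\{0,\dots,r\}$, a \emph{$D$-equivalence} is a map which is a rational equivalence on $\Phi^H$ whenever $\dim H\in D$.

\begin{lemma}\label{lem:lift}
The $\cO$-algebras whose underlying spectra are local for the $D$-equivalences form a reflective subcategory of $\Alg_\cO$. The reflection is Bousfield localisation on underlying spectra.
\end{lemma}

\begin{proof}
Let $\cW$ be the class of algebra maps which are $D$-equivalences. By Proposition \ref{prop:free}, $\bP$ takes $D$-equivalences into $\cW$. The class $\cW$ has the two-out-of-three property and is closed under geometric realisations. It is closed under coproducts, because the bar resolution expresses $\coprod_iR_i$ naturally as the realisation of $\bP(\bigvee_i\bP^\bullet R_i)$. So it is closed under all colimits in the arrow category, and is strongly saturated.

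Choose a set $\cW_0$ generating the $D$-equivalences of spectra as a strongly saturated class, and localise $\Alg_\cO$ at $\bP\cW_0$ \cite[5.5.4.15, 5.5.4.16]{HTT}. By adjunction, an algebra is local exactly when its underlying spectrum is. The localisation maps lie in the strongly saturated class generated by $\bP\cW_0$, hence in $\cW$.
\end{proof}

Taking $D=\{0,\dots,r\}$ shows that inverting the rational equivalences produces the full subcategory $\Alg_{\cO,\Q}$ of rational algebras. For $D=\{d\}$ we write $\Lambda_d$ for the localisation, and $\cC_d\subseteq\Sp^G_\Q$ and $\cA_d\subseteq\Alg_{\cO,\Q}$ for the local objects. The next lemma is well known in various forms; compare \cite{BBG}.

\begin{lemma}\label{lem:stratum}
Geometric fixed points give an equivalence
\[
\Phi\colon\cC_d\xrightarrow{\ \simeq\ }\prod_{(H),\ \dim H=d}\Fun(BW_GH,\Sp_\Q).
\]
For $X\in\cC_d$ and any $K\le G$, the natural map
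\[
X^K\lra\prod_{(L)}(\Phi^LX)^{hW_KL}
\]
is an equivalence, where $L$ runs over the $K$-conjugacy classes of $d$-dimensional subgroups of $K$. The summand $\epsilon_KX^K$ is the product of the factors with $L$ full. In particular $\Phi^KX\simeq0$ if $\dim K<d$, and $\Phi^KX\simeq\epsilon_KX^K$ if $\dim K=d$.
\end{lemma}

\begin{proof}
Regard $\Phi$ as defined on all of $\Sp^G_\Q$, and let $\Psi$ be its right adjoint. Adjunction and \eqref{eq:MZ} give $(\Psi Y)^K\simeq\prod_{(L)}Y_L^{hW_KL}$. The idempotent $\epsilon_K$ acts on each factor by its mark at $L$.

So $\Psi Y$ is trivial on restriction to subgroups of dimension less than $d$. If $\dim K=d$, every proper full subgroup of $K$ has dimension less than $d$, and hence $\Phi^K\Psi Y\simeq\epsilon_K(\Psi Y)^K$. The counit identifies this with the factor $Y_K$. Thus $\Psi$ is fully faithful. Its image consists of the objects local for the maps inverted by $\Phi$, which is $\cC_d$.
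\end{proof}

\subsection{The fracture cube}
Let $\cP$ be the poset of non-empty subsets of $\{0,\dots,r\}$. A \emph{fracture diagram} is a functor $R\colon\cP\to\Alg_{\cO,\Q}$ such that $R_D\in\cA_{\max D}$ for all $D$, and $R_D\to R_{D\cup\{d\}}$ is a $\Lambda_d$-localisation whenever $d>\max D$.

\begin{proposition}\label{prop:fracture}
The limit functor is an equivalence from fracture diagrams to $\Alg_{\cO,\Q}$. Its inverse takes $R$ to the diagram with value $\Lambda_{d_k}\cdots\Lambda_{d_0}R$ at $\{d_0<\dots<d_k\}$.
\end{proposition}

\begin{proof}
Consider full cubes, indexed also on the empty set, which restrict to fracture diagrams and in which each $R_\emptyset\to R_{\{d\}}$ is a $\Lambda_d$-localisation. Such a cube is built from $R_\emptyset$ by applying $\mathrm{id}\to\Lambda_d$ for $d=0,\dots,r$ in turn. So evaluation at $\emptyset$ is an equivalence from these cubes to $\Alg_{\cO,\Q}$. It remains to see that they are exactly the limit cones of fracture diagrams. This can be checked on underlying spectra.

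Let $F_d$ be the fibre of $\mathrm{id}\to\Lambda_d$. If $\Phi^HY\simeq0$ for $\dim H<d$, then $\Phi^HF_dY\simeq0$ for $\dim H\le d$, by Lemma \ref{lem:stratum}. So the total fibre $F_r\cdots F_0R_\emptyset$ of our cube is trivial.

Conversely, take the limit cone of a fracture diagram and apply $\Phi^H$, where $\dim H=d$. The vertices with $\max D>d$ vanish, so the face $D\subseteq\{0,\dots,d\}$ is cartesian. In this face the edges $D\to D\cup\{d\}$ with $D\neq\emptyset$ are equivalences. Hence so is the remaining edge $\Phi^HR_\emptyset\to\Phi^HR_{\{d\}}$.
\end{proof}

\section{Restrictions and norms as a single functor}\label{sec:gamma}

The purpose of this section is to prove the following result. We write $R^S$ for the spectrum of $G$-maps from $S_+$ to $R$.

\begin{theorem}\label{thm:gamma}
There is a functor $\Gamma\colon\Alg_{\cO,\Q}\to\Fun(\cI,\CAlg_\Q)$, compatible with maps of operads, with the following properties.
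\begin{enumerate}
\item On backward maps, the underlying diagram of spectra of $\Gamma R$ is a functor of the underlying $G$-spectrum of $R$. It receives a natural map from $S\mapsto R^S$. At $G/K$ this is the projection $R^K\to\epsilon_KR^K$, and it is a ring map on homotopy groups.
\item Let $T=\coprod_iK/H_i$ be admissible. Consider the operation $\bigotimes_i\pi_*\Gamma R(G/H_i)\to\pi_*\Gamma R(G/K)$ which applies the forward maps and multiplies. The natural maps $\epsilon_H\pi_*^HR\to\Phi^H_*R$ carry this operation to $\mu_T$.
\end{enumerate}
\end{theorem}

\subsection{Rigidifying spans}
Vector bundles are finite-dimensional and Euclidean. A $G$-vector bundle over an orbit is \emph{flat} if the identity components of the isotropy groups act trivially on the fibres. We define a topological category $\tI$.

An object $x=(S,E,F)$ consists of an orbit $S$, a $G$-vector bundle $F$ over $S$, and a flat $G$-vector bundle $E$ whose invariant sections form an oriented line. Write $E^+$ for the open positive ray of this line.

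Given a span $S\xleftarrow{p}T\xrightarrow{q}S'$ in $\cI$, the bundle $q_*p^*E$ has fibres $\bigoplus_{q(t)=s'}E_{p(t)}$. It is flat, and it has the same invariant sections as $E$, because $p$ is full and $E$ is flat. A morphism $x\to x'$ is an isomorphism class of such spans equipped with isometric $G$-embeddings
\[
\lambda\colon q_*p^*E\lra E',\qquad\kappa\colon q_*p^*F\lra F',
\]
where $\lambda$ carries $E^+$ to $E'^+$. Composition is by pullback.

An automorphism of the span compatible with $\lambda$ is the identity, since $\lambda$ takes the summands indexed by different $t$ to orthogonal non-zero subspaces. So $\Aut(T)$ acts freely on the compact manifold of quadruples $(p,q,\lambda,\kappa)$. We topologise $\tI(x,x')$ as the disjoint union of the quotients, over the isomorphism classes of $T$.

The space of $n$-simplices of $\cI$ is the classifying space of the topological groupoid of staircases of strict pullback squares. The nerve of $\tI$ has the same description in terms of decorated staircases with fixed vertices, as these have no automorphisms. Forgetting the decorations therefore gives a functor $\tI\to\cI$.

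\begin{lemma}\label{lem:cocart}
The functor $\tI\to\cI$ is a cocartesian fibration. Its fibre over $G/K$ is the $\infty$-category of pairs $(\bar E,F)$ and isometric embeddings, where $\bar E$ is a representation of $\pi_0K$ without fixed vectors and $F$ is a representation of $K$. An increasing sequence of pairs into which every pair eventually embeds is cofinal in this fibre.
\end{lemma}

\begin{proof}
The projection $(p,q,\lambda,\kappa)\mapsto(p,q)$ is an $\Aut(T)$-equivariant fibre bundle. So the homotopy fibre of $\tI(x,x')\to\cI(S,S')$ over a span is the space of embeddings $(\lambda,\kappa)$. It follows that the morphisms with $\lambda$ and $\kappa$ invertible are cocartesian, and that the fibres are as stated. For cofinality, note that the spaces of embeddings of a fixed pair into the terms of the sequence have contractible colimit.
\end{proof}

\subsection{The construction}
Let $X$ be an orthogonal $G$-spectrum and $x=(S,E,F)$. For an inner product space $U$, let $\gamma_xX(U)$ be the space of continuous $G$-equivariant families of based maps
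\[
f_{s,e}\colon S^{U\otimes F_s}\lra X\big(U\otimes(E_s\oplus F_s)\big),\qquad(s,e)\in S\times E^+ .
\]
This is an orthogonal spectrum. The group $O(U)$ acts by conjugation. Suspension by $u\in S^{U'}$ smashes $f_{s,e}$ with the identity of $S^{U'\otimes F_s}$ and with the point $u\otimes e(s)\in S^{U'\otimes E_s}$, and then applies the structure map of $X$. The contractible parameter $e$ is there to absorb the rescaling of the diagonal that occurs in a norm.

Next define a topological coloured operad $\cQ$, with colours the objects of $\tI$. An operation $(x_1,\dots,x_k)\to x'$ consists of morphisms $(p_i,q_i,\lambda_i,\kappa_i)\colon x_i\to x'$ and an equivariant section $\theta$ of the bundle
\[
s'\longmapsto\cO\Big(\coprod_iq_i^{-1}(s')\Big)
\]
over $S'$. Composition uses that of $\tI$ and that of $\cO$. The sections $\theta$ form a space $\cO(T)^K$ with $T$ admissible. So forgetting $\theta$ is a fibre bundle with contractible fibres, and $\cQ$ is equivalent to the cocartesian $\infty$-operad $\tI^{\sqcup}$.

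\begin{proof}[Proof of Theorem \ref{thm:gamma}]
Let $R$ be an $\cO$-algebra. We make $\gamma R$ into a $\cQ$-algebra. Take an operation as above, elements $f^i\in\gamma_{x_i}R(U_i)$, and $(s',e')\in S'\times E'^+$. Let $e_i\in E_i^+$ be the section which $\lambda_i$ carries to $e'$. Form the composite
\begin{multline*}
\bigwedge_i\bigwedge_{q_i(t)=s'}S^{U_i\otimes F_{i,p_i(t)}}
\xrightarrow{\ \bigwedge f^i_{p_i(t),e_i}\ }
\bigwedge_i\bigwedge_{q_i(t)=s'}R\big(U_i\otimes(E_i\oplus F_i)_{p_i(t)}\big)\\
\xrightarrow{\ \theta(s')\ }
R\Big(\bigoplus_iU_i\otimes\big(q_{i*}p_i^*(E_i\oplus F_i)\big)_{s'}\Big).
\end{multline*}
Extend it along the embeddings, by suspending with the identity on the complements of the $\kappa_i$ and with the origin in the complements of the $\lambda_i$. The result is an element of $\gamma_{x'}R(\bigoplus_iU_i)$.

This construction commutes with suspension in each variable, because $\lambda_i$ takes the tuple $(u\otimes e_i(p_i(t)))_t$ to $u\otimes e'(s')$. It is associative, unital and symmetric because the action of $\cO$ on $R$ is.

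A strict $\cQ$-algebra in orthogonal spectra determines, functorially, an algebra in $\Sp$ over the associated $\infty$-operad. By \cite[2.4.3.18]{HA}, an $\tI^\sqcup$-algebra in $\Sp$ is a functor $\tI\to\CAlg$. Define $\Gamma R$ to be the left Kan extension of this functor along $\tI\to\cI$.

By Lemma \ref{lem:cocart}, the Kan extension is a sequential colimit in each fibre. Hence
\[
\pi_j\Gamma R(G/K)=\colim_{\bar E,F}\ \colim_m\ \big[S^{j+m+mF},R(\R^m\oplus m\bar E\oplus mF)\big]^K=\pi_j^K(S^{\infty\bar\rho}\wedge R).
\]
So $\Gamma$ preserves stable equivalences and descends to $\Alg_\cO$. For rational $R$ we obtain $\pi_*\Gamma R(G/K)=\epsilon_K\pi_*^KR$. The construction is visibly compatible with maps of operads.

Over a backward map we may take $\theta$ to be the unit of $\cO$, and then the multiplication of $R$ is not used. The objects $(S,\R,0)$ give a section of $\tI\to\cI$ over the backward maps, and $\gamma_{(S,\R,0)}R\simeq R^S$ for fibrant $R$. Binary operations over identity spans give the usual product on equivariant homotopy groups. This proves (1).

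The map to $\Phi^K_*R$ takes $K$-fixed points of a representing map. The $K$-fixed points of the displayed composite give the defining formula for $\mu_T$, up to a positive rescaling of spheres. This proves (2).
\end{proof}

\section{A non-equivariant model}\label{sec:nonequiv}

\subsection{The strata}
Let $\cN_d\subseteq\Fun(\cI,\CAlg_\Q)$ consist of the functors which are right Kan extended from $\cI_d$. By the factorisation system, the inclusion of the backward maps into the comma category $S\downarrow\cI_d$ has a right adjoint, so it does not change limits. These backward maps form the $\infty$-groupoid of full maps $T\to S$ with $d(T)=d$. Therefore $B\in\cN_d$ if and only if, for every $K$, the map
\begin{equation}\label{eq:ran}
B(G/K)\lra\prod_{(L)}B(G/L)^{hW_KL}
\end{equation}
is an equivalence. Here $L$ runs over the $K$-conjugacy classes of $d$-dimensional full subgroups of $K$.

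\begin{proposition}\label{prop:strata}
The functor $\Gamma$ restricts to an equivalence $\cA_d\simeq\cN_d\simeq\Fun(\cI_d,\CAlg_\Q)$.
\end{proposition}

\begin{proof}
Let $X\in\cC_d$ and $\dim K=d$. The $W_GK$-invariant idempotent $\epsilon_K$ splits $X^K$ as a spectrum with $W_GK$-action, naturally in $X$. The summand $\epsilon_KX^K$ maps by equivalences to $\Gamma X(G/K)$ and to $\Phi^KX$, by Theorem \ref{thm:gamma}(1) and Lemma \ref{lem:stratum}. So on the maximal subgroupoid $\cI_d^\simeq$ we may identify $\Gamma$ with the equivalence $\Phi\colon\cC_d\simeq\Fun(\cI_d^\simeq,\Sp_\Q)$.

Now let $K$ be arbitrary and $R\in\cA_d$. By Lemma \ref{lem:stratum}, the composite of $R^K\to\Gamma R(G/K)$ with \eqref{eq:ran} is the projection onto $\epsilon_KR^K$. So \eqref{eq:ran} is an equivalence and $\Gamma R\in\cN_d$.

The functor $\Gamma\colon\cA_d\to\Fun(\cI_d,\CAlg_\Q)$ commutes with the forgetful functors to $\cC_d$. Both forgetful functors are conservative, preserve geometric realisations and have left adjoints. By \cite[4.7.3.16]{HA} it is enough to show that the comparison map of free objects is an equivalence.

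The free object of $\cA_d$ on $X$ is $\Lambda_d\bP X$. The free diagram on $X$ has value
\[
\Sym\Big(\bigvee_{(H)}(\Phi^HX)_{hW_KH}\Big)
\]
at $G/K$, where $H$ runs over the conjugacy classes of admissible subgroups of $K$. The groups $W_KH$ are finite, so the homotopy of this ring is the source of the map in Proposition \ref{prop:free}. By Theorem \ref{thm:gamma}(2), the comparison map induces the map of that proposition, which is an isomorphism.
\end{proof}

\subsection{Gluing}
For $b<\dim K$, let
\[
\Theta^b_K=\prod_{(L)}H^*(BW_KL)
\]
be the degreewise product over the conjugacy classes of $b$-dimensional full subgroups of $K$. If $B\in\cN_b$, then $\pi_*B(G/K)$ is a $\Theta_K^b$-algebra by \eqref{eq:ran}.

Let $V$ be a complex representation of $K$ with $V^K=0$. The Euler classes of the $W_KL$-representations $V^L$ assemble to an element $\chi(V)\in\Theta^b_K$. Let $\cE_K$ be the multiplicative set of these elements. Each $\chi(V)$ has finitely many homogeneous components, supported on complementary idempotents. So localisation at $\cE_K$ preserves gradings.

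\begin{lemma}\label{lem:euler}
Let $R\in\cA_b$ and $\dim K=d>b$. Then $\pi_*\Gamma R(G/K)\to\pi_*\Gamma\Lambda_dR(G/K)$ is localisation at $\cE_K$.
\end{lemma}

\begin{proof}
The map is $\epsilon_K\pi^K_*R\to\Phi_*^KR=\colim_V\epsilon_K\pi_*^K(S^V\wedge R)$, and complex representations are cofinal in this colimit. The $K$-spectrum $S^V\wedge R$ is again local for the $\{b\}$-equivalences, since induction and smashing with $S^{-V}$ preserve them. Lemma \ref{lem:stratum}, for the group $K$, gives
\[
\epsilon_K\pi_*^K(S^V\wedge R)=\prod_{(L)\text{ full}}\pi_*\big(S^{V^L}\wedge\Phi^LR\big)^{hW_KL}.
\]
The Thom classes of the complex representations $V^L$ make this a free $\epsilon_K\pi_*^KR$-module of rank one, on an inhomogeneous generator. In these bases $S^V\to S^{V\oplus V'}$ induces multiplication by $\chi(V')$. The colimit is therefore the localisation.
\end{proof}

\begin{theorem}\label{thm:nonequiv}
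The $\infty$-category $\Alg_{\cO,\Q}$ is equivalent to the full subcategory of $\Fun(\cP\times\cI,\CAlg_\Q)$ on those $B$ which satisfy the following for every $D\in\cP$, with $b=\max D$.
\begin{enumerate}
\item[(a)] $B_D\in\cN_b$.
\item[(b)] If $\dim K=d>b$, then $\pi_*B_D(G/K)\to\pi_*B_{D\cup\{d\}}(G/K)$ is localisation at $\cE_K$.
\end{enumerate}
The equivalence applies $\Gamma$ to the fracture diagram.
\end{theorem}

\begin{proof}
Let $R\in\cA_b$ and $R'\in\cA_d$ with $b<d$. By Proposition \ref{prop:strata}, the map $\Map(R,R')\to\Map(\Gamma R,\Gamma R')$ is identified with
\[
\Map(\Gamma\Lambda_dR|_{\cI_d},\Gamma R'|_{\cI_d})\lra\Map(\Gamma R|_{\cI_d},\Gamma R'|_{\cI_d}).
\]
Suppose a map $Y\to Y'$ of $E_\infty$-rings induces a localisation on homotopy rings. By flatness $Y'\otimes_YY'\simeq Y'$, so the map is an epimorphism. A map $Y\to Y''$ factors through it exactly when $Y''\to Y''\otimes_YY'$ is an equivalence. The same holds objectwise for diagrams.

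By Lemma \ref{lem:euler}, $\Map(R,R')$ is therefore the union of those components of $\Map(\Gamma R,\Gamma R')$ which send $\cE_K$ to units for every $d$-dimensional $K$. Call such maps \emph{Euler-inverting}.

Consider the $\infty$-category, over the poset $\{0<\dots<r\}$, of pairs $(R,d)$ with $R\in\cA_d$, and likewise that of pairs $(B,d)$ with $B\in\cN_d$. We have shown that $\Gamma$ identifies the first with a subcategory of the second. This subcategory contains all objects, all maps within a fibre, and exactly the Euler-inverting maps between different fibres.

Now pass to lifts of the map $\max\colon\cP\to\{0<\dots<r\}$. We find that $\Gamma$ is fully faithful on diagrams with $R_D\in\cA_{\max D}$. Its image consists of the $B$ which satisfy (a) and for which $B_D\to B_{D'}$ is Euler-inverting whenever $\max D<\max D'$.

Condition (b) implies this last property, since $B_D\to B_{D'}$ factors through $B_{D\cup\{\max D'\}}$. By Lemma \ref{lem:euler} and Proposition \ref{prop:strata}, (b) holds exactly when the corresponding diagram of algebras is a fracture diagram. Proposition \ref{prop:fracture} completes the proof.
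\end{proof}

\section{An algebraic model for rational commutative ring $G$-spectra}\label{sec:alg}

\subsection{The model}
A \emph{flag} of shape $(m,n)$ is a pair of chains of subgroups with a common top,
\[
\sigma=(H_0\le\dots\le H_n=K=L_0\ge\dots\ge L_m),
\]
in which each $H_{j-1}\le H_j$ is admissible and each $L_i\le L_{i-1}$ is full. We identify $\sigma$ with the array of orbits $G/(L_i\cap H_j)$. The automorphism group of this diagram is the compact Lie group
\[
W(\sigma)=\Big(\bigcap_iN_GL_i\cap\bigcap_jN_GH_j\Big)\Big/(L_m\cap H_0).
\]
Restricting the array along monotone maps $\alpha\colon[m']\to[m]$ and $\beta\colon[n']\to[n]$ gives another flag $(\alpha,\beta)^*\sigma$.

Let $\Fl$ be the topological category of flags, in which a morphism $\tau\to\sigma$ is a pair $(\alpha,\beta)$ together with an isomorphism of diagrams of orbits $(\alpha,\beta)^*\sigma\cong\tau$. The morphism is \emph{marked} if $\alpha$ and $\beta$ preserve last elements. Let $\cJ$ be the ordinary category obtained from $\Fl$ by taking path components of the morphism spaces.

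A morphism $\tau\to\sigma$ of $\cJ$ determines a homomorphism $W(\sigma)\to W(\tau)$ up to conjugation by $W(\tau)^\circ$. So
\[
\cH(\sigma)=H^*(BW(\sigma)^\circ)
\]
defines a functor from $\cJ$ to polynomial rings on generators of positive even degree. For an $\cH(\sigma)$-cdga $A(\sigma)$ we write $\bar A(\sigma)=\Q\otimes^{\mathbb L}_{\cH(\sigma)}A(\sigma)$, which is computed by a finite Koszul complex. We call $A(\sigma)$ \emph{derived complete} if the homotopy limit of the tower of multiplications by $x$ is zero for each polynomial generator $x$.

Write $[K]$ for the flag of shape $(0,0)$, and $[K,L]$ for the flag $K\ge L$ of shape $(1,0)$. By \eqref{eq:MZ}, the homomorphism $W[K,L]\to W[K]$ has open image, and its kernel is $W_KL$. Let $W'$ be the preimage of $W[K]^\circ$, and put $Q_{K,L}=\pi_0W'$. This finite group acts on $[K,L]$ in $\cJ$, under $[K]$. The Serre spectral sequence of $BW_KL\to BW'\to BW[K]^\circ$ is concentrated in even degrees, so
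\begin{equation}\label{eq:serre}
\Q\otimes_{\cH[K]}\cH[K,L]^{Q_{K,L}}\cong H^*(BW_KL).
\end{equation}

\begin{definition}\label{def:model}
An object of $d\cM(G,\cO)$ is a functor $A\colon\cP\times\cJ\to\cdga$, written $(D,\sigma)\mapsto A_D(\sigma)$, together with a natural map $\cH(\sigma)\to A_D(\sigma)$. We require the following for every $D$, with $b=\max D$.
\begin{enumerate}
\item Each $A_D(\sigma)$ is derived complete.
\item Each marked morphism $\tau\to\sigma$ induces a quasi-isomorphism $\bar A_D(\tau)\to\bar A_D(\sigma)$.
\item For each $K$, the map
\[
H^*A_D[K]\lra\prod_{(L)}\big(H^*A_D[K,L]\big)^{Q_{K,L}}
\]
is an isomorphism. The product is over the $K$-conjugacy classes of $b$-dimensional full subgroups of $K$.
\item If $\dim K=d>b$, then $H^*\bar A_D[K]\to H^*\bar A_{D\cup\{d\}}[K]$ is localisation at $\cE_K$.
\end{enumerate}
Morphisms are natural transformations under $\cH$, and weak equivalences are the objectwise quasi-isomorphisms.
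\end{definition}

To interpret (4), note that (3) gives a ring map $\prod_{(L)}\cH[K,L]^{Q_{K,L}}\to H^*\bar A_D[K]$. This kills the finitely many generators of $\cH[K]$, so by \eqref{eq:serre} it factors through $\Theta^b_K$.

\begin{theorem}\label{thm:main}
There is an equivalence of $\infty$-categories
\[
\Alg_{\cO,\Q}\simeq d\cM(G,\cO)[\text{quasi-isomorphisms}^{-1}].
\]
If $R$ corresponds to $A$, then $\Phi^KR\simeq\bar A_{\{\dim K\}}[K]$.
\end{theorem}

We prove this in Subsection \ref{sub:proof}, after three preparatory steps.

\subsection{Subdivision}
A \emph{grid} in $\cI$ is a functor $[m]\times[n]\to\cI$ which takes the first direction to backward maps and the second to forward maps. Every flag is a grid. We use grids, and not simplices, because spans can vary in continuous families that are not conjugate, while grids cannot.

\begin{lemma}\label{lem:grids}
The space of grids of shape $(m,n)$ is the classifying space $\coprod_\sigma BW(\sigma)$ of the topological groupoid of flags of that shape. Thus $\Fl\to\Delta\times\Delta$ is the right fibration classified by the bisimplicial space of grids.
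\end{lemma}

\begin{proof}
By uniqueness of factorisations, a grid is determined by its restriction to the edge path through $(0,n)$. This is a diagram $G/H_0\to\dots\to G/K\leftarrow\dots\leftarrow G/L_m$ in $\Orb$. Build it from $G/K$ by attaching one arrow $T\to S$ at a time, with $S$ already present.

Suppose that before such a step the space of diagrams is $\coprod_\tau B\Aut(\tau)$. Afterwards it is a disjoint union of homotopy orbit spaces for the actions of $\Aut(T)\times\Aut(\tau)$ on the spaces of full, or admissible, maps $T\to S$. By \eqref{eq:MZ} these actions have open orbits. So the new space is the disjoint union of the classifying spaces of the stabilisers, and these are the automorphism groups of the enlarged diagrams.
\end{proof}

Let $\ell\colon\Fl\to\cI$ be the functor taking a grid to its last vertex.

\begin{lemma}\label{lem:subdivision}
Restriction along $\ell$ identifies $\Fun(\cI,\CAlg_\Q)$ with the full subcategory of $\Fun(\Fl,\CAlg_\Q)$ on the functors which invert the marked morphisms.
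\end{lemma}

\begin{proof}
For $x\in\cI$, the comma category $\ell\downarrow x$ is the category of grids over $x$. Let $\sigma$ be such a grid, of shape $(m,n)$. Factor each map $\sigma(i,j)\to x$ as a backward map $\sigma(i,j)\to\sigma'(j)$ followed by a forward map. The middle term does not depend on $i$, and the $\sigma'(j)$ form a grid $\sigma'$ of shape $(0,n)$.

Appending $\sigma'$ to $\sigma$ gives a grid $\sigma^+$ of shape $(m+1,n)$. Appending $x$ to $\sigma'$ gives a grid $\sigma''$ of shape $(0,n+1)$. Since factorisations are unique, we obtain natural transformations on $\ell\downarrow x$,
\[
\sigma\lra\sigma^+\longleftarrow\sigma'\lra\sigma''\longleftarrow[x],
\]
in which the leftward maps are marked. When $\sigma=[x]$, the two rightward maps have marked retractions. So after inverting the marked morphisms there is a transformation from the identity to the constant functor at $[x]$ which is invertible at $[x]$. This says that $[x]$ becomes terminal.

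Localisation functors are cofinal. Hence, if $F$ inverts the marked morphisms, its left Kan extension satisfies $\ell_!F(x)\simeq F[x]$. Every grid receives a marked morphism from its last vertex, so the unit $F\to\ell^*\ell_!F$ is an equivalence. Taking $F=\ell^*B$ shows that the counit $\ell_!\ell^*B\to B$ is an equivalence too.
\end{proof}

\subsection{Koszul duality}
The projection $\pi\colon\Fl\to\cJ$ is a map of right fibrations over $\Delta\times\Delta$. It is therefore a right fibration, with fibres $BW(\sigma)^\circ$. Right Kan extension along $\pi$ is computed on the fibres, so $(\pi_*F)(\sigma)=F(\sigma)^{hW(\sigma)^\circ}$. In particular $(\pi_*\Q)(\sigma)=C^*(BW(\sigma)^\circ)$.

\begin{lemma}\label{lem:koszul}
The functor $\pi_*\colon\Fun(\Fl,\CAlg_\Q)\to\Fun(\cJ,\CAlg_\Q)_{\pi_*\Q/}$ is fully faithful. Its image consists of the objectwise derived complete algebras, and its inverse is $A\mapsto\Q\otimes_{\pi^*\pi_*\Q}\pi^*A$.
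\end{lemma}

\begin{proof}
The last formula gives the left adjoint. The unit and counit can be examined on one fibre $BW$, with $W$ connected, and on underlying modules. There the result is known \cite{PW}, and we recall the argument.

Put $C=C^*(BW)$. Then $\Q$ is a finite Koszul complex over $C$, so $\Q\otimes_C-$ preserves limits. The counit $\Q\otimes_CY^{hW}\to Y$ is an equivalence for coinduced $Y$, since $\Q\otimes_C\Q\simeq C^*(W)$ by the Eilenberg--Moore theorem. Every $Y$ is a limit of coinduced objects, so the counit is always an equivalence. The image of $(-)^{hW}$ thus consists of the modules local with respect to the Koszul complex. These are the derived complete modules.
\end{proof}

\subsection{Formality}

\begin{proposition}\label{prop:formal}
There is an equivalence $\pi_*\Q\simeq\cH$ in $\Fun(\cJ,\CAlg_\Q)$ which induces the identity on cohomology.
\end{proposition}

\begin{proof}
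\emph{Step 1: real coefficients.} For a flag $\sigma$ and a manifold $M$, consider smooth locally trivial families over $M$ of diagrams of orbits isomorphic to $\sigma$. Equip such a family with a locally constant choice of path component of the space of isomorphisms from $\sigma$ to the fibre. These objects form a stack $\cX_\sigma$, which is the stack of principal $W(\sigma)^\circ$-bundles. Restricting families along $(\alpha,\beta)$ makes $\sigma\mapsto\cX_\sigma$ a contravariant pseudofunctor on $\cJ$. Its underlying diagram of homotopy types classifies $\pi$.

Let $\cX_\sigma^\nabla$ be the stack of such bundles with a connection. The transition functors are extensions of structure group, so they carry connections along. Connections form an affine space, so $\cX^\nabla_\sigma\to\cX_\sigma$ is an equivalence on underlying homotopy types.

An object of $\cX_\sigma^\nabla(M)$ has a Chern--Weil homomorphism from the ring $\cH(\sigma)\otimes\R$ of invariant polynomials to the de Rham algebra $\Omega^*(M)$. This is a map of cdgas. It is unchanged by isomorphisms of bundles with connection, and it is strictly natural in $M$ and $\sigma$. With the de Rham theorem, we obtain a map of diagrams
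\[
\cH(\sigma)\otimes\R\lra\operatorname*{holim}_{M\to\cX^\nabla_\sigma}\Omega^*(M)\simeq C^*(BW(\sigma)^\circ;\R).
\]
It is an equivalence by the Chern--Weil theorem for compact groups.

\emph{Step 2: a rational derivation.} Represent $\pi_*\Q$ by a projectively cofibrant diagram $A$ of cdgas. A subscript $\R$ will denote extension of scalars. The cohomology is of finite type, so Step 1 and cofibrancy give a map of diagrams $f\colon A_\R\to\cH_\R$ which induces the identity on cohomology. It is surjective, as $\cH$ has zero differential.

Let $\nu$ be the derivation of $\cH_\R$ which is multiplication by $n$ in degree $2n$. The map of square-zero extensions $1\oplus f\colon A\oplus A_\R\to A\oplus\cH_\R$ is a trivial fibration. Lift the algebra map $a\mapsto(a,\nu f(a))$ through it. This gives a natural derivation $A\to A_\R$ which commutes with the differential.

Compose with the $A$-linear map $A_\R\to A$ induced by a $\Q$-linear retraction $\R\to\Q$. We obtain a natural derivation $\delta$ of $A$, of degree zero and commuting with the differential, which acts on $H^{2n}A$ as multiplication by $n$.

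\emph{Step 3: splitting by weight.} Let $A'=A\otimes\Q[z]\otimes\Lambda(\eta)$, with $z$ of degree $0$ and $\eta$ of degree $1$, and give it the differential $d+\eta(\delta-z\partial_z)$. This is a diagram of cdgas with an additional grading by the power of $z$. The part $A'_n$ of weight $n$ is the homotopy fibre of $\delta-n$ on $A$. Its cohomology is a copy of $\cH^{2n}$ in each of the degrees $2n$ and $2n+1$, and zero elsewhere.

The truncations form a diagram of sub-cdgas $A''=\bigoplus_n\tau^{\le2n}A'_n$. Setting $z=1$ and $\eta=0$ gives a quasi-isomorphism $A''\to A$. Projecting to $H^{2n}$ in weight $n$ gives a quasi-isomorphism $A''\to\cH$. Both are natural maps of cdgas.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:proof}
The projective model structure on diagrams of cdgas is proper, and it presents the $\infty$-category of diagrams in $\CAlg_\Q$ \cite[1.3.4.25, 7.1.4.11]{HA}. So diagrams under $\cH$ present $\Fun(\cP\times\cJ,\CAlg_\Q)_{\cH/}$. A full subcategory closed under weak equivalences, such as $d\cM(G,\cO)$, presents the corresponding full subcategory.

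By Lemmas \ref{lem:subdivision} and \ref{lem:koszul} and Proposition \ref{prop:formal}, the functor $B\mapsto A=\pi_*\ell^*B$ embeds $\Fun(\cP\times\cI,\CAlg_\Q)$ into this $\infty$-category. Its image is defined by conditions (1) and (2) of Definition \ref{def:model}, and
\[
A_D(\sigma)=B_D(\ell\sigma)^{hW(\sigma)^\circ},\qquad\bar A_D(\sigma)\simeq B_D(\ell\sigma).
\]
It remains to translate conditions (a) and (b) of Theorem \ref{thm:nonequiv}.

The map \eqref{eq:ran} for $B_D$ is $W[K]$-equivariant. By Lemma \ref{lem:koszul}, it is an equivalence if and only if it becomes one on taking $W[K]^\circ$-homotopy fixed points. The homotopy orbits of $W[K]^\circ$ on the indexing space $\coprod_{(L)}BW_KL$ are $\coprod_{(L)}BW'$, in the notation of \eqref{eq:serre}. So the map on homotopy fixed points is
\[
A_D[K]\lra\prod_{(L)}B_D(G/L)^{hW'}=\prod_{(L)}A_D[K,L]^{hQ_{K,L}}.
\]
Rationally, the homotopy fixed points of a finite group are computed by invariants. Hence (a) is equivalent to (3).

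Given this, the two $\Theta^b_K$-algebra structures on $H^*\bar A_D[K]=\pi_{-*}B_D(G/K)$ agree. Indeed, both restrict to the same structure along the surjection $\prod_{(L)}H^*(BW')\to\Theta^b_K$. Hence (b) is equivalent to (4).

Finally, $B_{\{d\}}(G/K)=\Gamma\Lambda_dR(G/K)\simeq\Phi^KR$ when $d=\dim K$. \qed

\subsection{Rational $G$-spectra}
Take $\cO=\Eone$, so that $\Alg_{\cO,\Q}$ is the $\infty$-category of commutative algebras in $\Sp^G_\Q$.

\begin{corollary}\label{cor:modules}
The rational sphere corresponds to an object $\bA$ of $d\cM(G,\Eone)$ which is concentrated in even degrees and has zero differential. The $\infty$-category $\Sp^G_\Q$ is equivalent to that of differential graded $\bA$-modules which satisfy conditions (1)--(4) of Definition \ref{def:model}.
\end{corollary}

\begin{proof}
Let $B$ and $A$ be the diagrams associated to the sphere. If $W$ is connected, a rational spectrum $Y$ with $W$-action and even homotopy groups is a product of Eilenberg--Mac~Lane spectra with trivial action, since $BW$ has no odd cohomology. So $\pi_*Y^{hW}$ is a product of free $H^*(BW)$-modules in even degrees. It is derived complete, and the generators of $H^*(BW)$ act on it as a regular sequence with quotient $\pi_*Y$.

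We have $B_{\{d\}}(G/K)=\Q$ when $\dim K=d$. By (a), (b) and induction on the size of $D$, every $B_D(S)$ has even homotopy. Let $\bA=H^*A$, with zero differential. By the previous paragraph, $\bA$ is derived complete and $H^*\bar\bA=H^*\bar A$. So $\bA$ satisfies (1)--(4). It corresponds to a ring all of whose geometric fixed points are $\Q$, and such a ring is the rational sphere.

The stabilisation of commutative algebras over a given algebra is its category of modules, via square-zero extensions \cite[7.3.4.14]{HA}. We apply this both in $\Sp^G_\Q$ and in diagrams of cdgas. Conditions (1)--(4) are preserved by pullbacks, by the Mayer--Vietoris sequence. They hold for $\bA\oplus\Sigma^kM$ exactly when they hold for $M$. Stabilising Theorem \ref{thm:main} over the sphere now gives the result.
\end{proof}

\part{The circle group and equivariant elliptic cohomology}

\section{The model for the circle}

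Let $G=\T$, and write $H^*(B\T)=\Q[c]$. Let $P_\cO$ be the poset of positive integers in which $n\preceq m$ when $C_n$ is an admissible subgroup of $C_m$. It is discrete for $\Eone$, and it is ordered by divisibility for $\Comm$. For $\Q[c]$-cdgas $N_1,N_2,\dots$ put
\[
\cE^{-1}\prod_nN_n=\colim_j\Big(\prod_{n\le j}N_n[c^{-1}]\times\prod_{n>j}N_n\Big).
\]

\begin{theorem}\label{thm:circle}
Rational $\cO$-algebras in $\T$-spectra are modelled by the category of triples consisting of
\begin{itemize}
\item a functor $N$ from $P_\cO$ to derived complete $\Q[c]$-cdgas,
\item a cdga $V$, and
\item a map of cdgas $V\to\cE^{-1}\prod_nN_n$.
\end{itemize}
The weak equivalences are the maps which are quasi-isomorphisms on $V$ and on each $N_n$. The triple associated to $R$ has $V\simeq\Phi^\T R$ and $N_n\simeq(\Phi^{C_n}R)^{h\T}$.
\end{theorem}

\begin{proof}
The diagrams of Theorem \ref{thm:nonequiv} have the form $B_{\{0\}}\to B_{\{0,1\}}\leftarrow B_{\{1\}}$. The first term is determined by its restriction $Y$ to $\cI_0$. The other two are determined by their values at $\T/\T$. By (b), the middle value is the localisation of $\prod_nY(\T/C_n)^{h\T/C_n}$ at $\cE_\T$.

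The functor $P_\cO\times B\T\to\cI_0$ is bijective on objects. On non-empty mapping spaces it is $\T\to\T/C_m$, which is a rational homology equivalence. It therefore induces an equivalence on functors to $\Sp_\Q$, and hence on functors to $\CAlg_\Q$. By Koszul duality, as in Lemma \ref{lem:koszul}, $Y$ amounts to the functor $N$ with $N_n=Y(\T/C_n)^{h\T}$.

For the character $z^j$, the $n$th component of $\chi(z^j)$ is a non-zero multiple of $c$ if $n\mid j$, and is $1$ otherwise. So the localisation is $\cE^{-1}\prod_nN_n$. This proves the theorem with triples understood $\infty$-categorically.

Strict triples form a cocartesian fibration over the category of strict functors $N$, with fibre the cdgas over $\cE^{-1}\prod_nN_n$. All cdgas are fibrant, so this fibre presents the $\infty$-categorical slice. The functor $\cE^{-1}\prod_n$ preserves quasi-isomorphisms. In this situation, localisation gives a cocartesian fibration whose fibres are the localised fibres \cite[Proposition 2.1.4]{Hin}. So strict triples present the $\infty$-category of triples.
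\end{proof}

The ring $\cE^{-1}\prod_nN_n$ does not depend on the maps between the $N_n$. Since $\Gamma$ and $\Lambda_d$ are compatible with the map of operads $\Eone\to\Comm$, the proof gives the following.

\begin{corollary}\label{cor:refine}
Let $R$ be a rational na\"ive-commutative ring $\T$-spectrum. The space of refinements of $R$ to a commutative orthogonal ring $\T$-spectrum is equivalent to the space of extensions of the family $(\Phi^{C_n}R)_{n\ge1}$ to a functor from the divisibility poset to $\Fun(B\T,\CAlg_\Q)$. \qed
\end{corollary}

\section{Norms on $\T$-equivariant elliptic cohomology}

\subsection{The ring $EC$}
We recall what we need from \cite{Gre} and \cite[Part 2]{BGK}. Let $C$ be an elliptic curve over a non-zero $\Q$-algebra $k$. Let $C\langle n\rangle$ be the subscheme of points of exact order $n$, and let $k_n$ be its coordinate ring, a finite \'etale $k$-algebra. Let $\cK$ be the ring of meromorphic functions with poles only at torsion points. The coordinate data provide units $t_n\in\cK$ vanishing to first order along $C\langle n\rangle$, and a differential $u=Dt$, which is placed in degree $2$.

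The ring $EC$ corresponds to a commutative $k$-algebra in $d\cA(\T)$, so it is a na\"ive-commutative algebra over the Eilenberg--Mac~Lane spectrum $Hk$. Let $\cF$ be the family of finite subgroups. The ring $NC=\pi_*^\T(DE\cF_+\wedge EC)$ is an algebra over $\prod_n\Q[c]$. By construction, its $n$th idempotent summand is
\[
e_nNC=\big\{x\in\Q[c^{\pm1}]\otimes\cK[u^{\pm1}]\ :\ \phi_n(x)\text{ is regular along }C\langle n\rangle\big\},
\]
where $\phi_n$ is the $\cK[u^{\pm1}]$-algebra map to $\cK[u^{\pm1}]$ sending $c$ to $t_n/u$.

\begin{lemma}\label{lem:ECstalk}
As an $E_\infty$-ring with $\T$-action, $\Phi^{C_n}EC$ is equivalent to the cdga $k_n[u^{\pm1}]$ with zero differential and trivial action.
\end{lemma}

\begin{proof}
Put $Y=\Phi^{C_n}EC$. The ring map $DE\cF_+\to D(\T/C_{n+})$ exhibits $e_nD(\T/C_{n+})$ as the cofibre of $c$ on $e_nDE\cF_+$. Since $c$ is injective on $e_nNC$, we get $\pi_*Y=e_n\pi_*^{C_n}EC=e_nNC/c$.

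The element $c$ acts bijectively on the ideal $\ker\phi_n\subseteq e_nNC$. The quotient by this ideal is the ring of elements of $\cK[u^{\pm1}]$ regular along $C\langle n\rangle$, with $c$ acting as $t_n/u$. Hence $\pi_*Y=k_n[u^{\pm1}]$.

The homotopy fixed point spectral sequence collapses, as it is concentrated in even degrees. So $\pi_*Y^{h\T}\to\pi_*Y$ is surjective, and $\pi_*Y^{h\T}$ is complete with respect to the kernel. Since $k_n$ is \'etale over $k$, the identity of $k_n$ lifts to a $k$-algebra map $k_n\to\pi_0Y^{h\T}$. Maps of $Hk$-algebras out of an \'etale algebra are determined by, and exist for, ring maps on $\pi_0$ \cite[7.5.4.6]{HA}. So this lift is realised by a map $Hk_n\to Y^{h\T}$.

Any lift of $u$ is a unit, and $\Q[u]$ is a free rational $E_\infty$-ring. We thus obtain a map $k_n[u^{\pm1}]\to Y^{h\T}$. Its adjoint is an equivariant map from $k_n[u^{\pm1}]$, with the trivial action, to $Y$. It is an isomorphism on homotopy groups.
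\end{proof}

\subsection{Strict commutativity}

\begin{theorem}\label{thm:elliptic}
Suppose given maps of graded rings $k_n[u^{\pm1}]\to k_m[u^{\pm1}]$ for $n\mid m$, forming a functor on the divisibility poset. Then the na\"ive-commutative ring $EC$ refines to a commutative orthogonal ring $\T$-spectrum whose geometric norms $\Phi_*^{C_n}EC\to\Phi_*^{C_m}EC$ are the given maps.

Such systems exist for all $C$ and all coordinate data, and the space of refinements of $EC$ has uncountably many components.
\end{theorem}

\begin{proof}
Regard the given maps as a diagram of cdgas with zero differential and trivial $\T$-action. By Lemma \ref{lem:ECstalk}, this extends the family $(\Phi^{C_n}EC)_n$. Corollary \ref{cor:refine} gives the refinement, and Theorem \ref{thm:gamma}(2) identifies its geometric norms.

For $n\mid m$, multiplication by $m/n$ on $C$ restricts to a map $C\langle m\rangle\to C\langle n\rangle$, and these maps are compatible with composition. Choose any homomorphism $\xi\colon\Q_{>0}\to\Q^\times$. Then
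\[
f\longmapsto f\circ[m/n]\quad(f\in k_n),\qquad u\longmapsto\xi(m/n)\,u
\]
defines a system as in the statement. There are uncountably many $\xi$, and distinct choices give distinct geometric norms on $\Phi_*^{C_n}EC$. They therefore lie in distinct components of the space of refinements.
\end{proof}

\end{document}
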